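\documentclass[leqno,11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\B}{\mathcal{B}_\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\nm}[1]{\left\lVert#1\right\rVert_{-1}}

\begin{document}
\title{Global controllability of porous media and Stefan systems by a localized control, with application to stabilization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\beta$ be Lipschitz, nondecreasing and of linear growth at infinity. We prove that the equation $\partial_ty=\Delta\beta(y)+\mathbf 1_{\OO_0}u$ is globally approximately controllable in arbitrarily small time, in every dimension, on every bounded domain and from every nonempty open set $\OO_0$. When $\beta$ is smooth and strongly monotone, we obtain small-time global exact controllability to trajectories, with no restriction on the size of the data. The two-phase Stefan problem with unequal diffusivities is covered, and it can be driven exactly to a pure phase. We apply the result to stochastic porous media systems, for which we obtain approximate controllability, a relaxed form of viability, and stabilization at any prescribed exponential rate.
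\end{abstract}

\section{Introduction}

This paper is concerned with the controlled porous media system
\begin{equation}\label{SPME}
\begin{cases}
dX(t)=\big(\Delta\beta(X(t))+f(X(t))+\mathbf 1_{\OO_0}u(t)\big)dt+\sigma(X(t))dW(t),\\
X(0)=\xi,
\end{cases}
\end{equation}
and, first of all, with its deterministic part
\begin{equation}\label{PME}
\partial_ty=\Delta\beta(y)+\mathbf 1_{\OO_0}u\ \text{ in }(0,T)\times\OO,\qquad \beta(y)=0\ \text{ on }(0,T)\times\partial\OO,\qquad y(0)=\xi.
\end{equation}
The set $\OO\subset\R^d$ is bounded, open and connected, the control acts on a nonempty open subset $\OO_0$, and $\beta$ is Lipschitz and nondecreasing. The model contains the quasilinear heat equation $\partial_ty=\operatorname{div}(\beta'(y)\nabla y)+\mathbf 1_{\OO_0}u$ and the enthalpy form of the two-phase Stefan problem.

Ciotir, Goreac and Munteanu \cite{CGM} asked whether an internal control can hold the moisture $X$ in a given set, or bring it exponentially fast to a target level. They gave quasi-tangency criteria for the first property and derived conditions on the coefficients that ensure the second. They also stressed the main obstacle: the nonlinearity sits in the leading operator. Their controls range over a compact set, and the criteria must be checked for each system. Here we allow unbounded controls, confine them to a small region, and ask whether the system can always be steered.

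For linear $\beta$, the controllability of \eqref{PME} is classical \cite{FI,LR}. For smooth nonlinear $\beta$, null controllability is known for small data: see \cite{Be} in dimension one, \cite{LZ,FLM} in higher dimension, and \cite{FLTM,KLZ} for related recent work. The closest global result is due to D\'iaz and Ramos \cite{DR}. They proved approximate controllability when $\beta$ is essentially linear at infinity, so that for large states the equation is a perturbation of one heat equation. They also showed that the property fails for fast diffusion. Other global results use a control acting on the whole domain \cite{CDDM} or a moving support \cite{Liu}. Gradient-dependent coefficients are studied in \cite{CL}, and the control of the transition region in the Stefan problem in \cite{Ba}. For stochastic equations with a single drift control, the recent results \cite{HSP,HL} concern a linear leading operator.

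To our knowledge, small-time global controllability of \eqref{PME} was open, even for smooth $\beta$ with $1\le\beta'\le2$. The usual fixed point argument leads to linear equations whose leading coefficient is only known to be bounded and measurable. Carleman estimates are not available for such equations, and unique continuation can fail for rough leading coefficients in several variables \cite{Mi}.

Assume that $\liminf_{|r|\to\infty}\beta(r)/r>0$. We prove the following, for every $d\ge1$, every $\OO_0$ and every $T>0$.
\begin{enumerate}
\item Equation \eqref{PME} can be steered from any state of $H^{-1}(\OO)$ to any neighbourhood of any other state (Theorem \ref{ThApprox}). No regularity of $\partial\OO$ is needed.
\item If $\partial\OO$ and $\beta$ are smooth and $\inf\beta'>0$, every state can be steered exactly onto every free trajectory. For null controllability, it suffices that $\beta$ be smooth near $0$ with $\beta'(0)>0$ (Theorem \ref{ThExact}).
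\item If $f$ and $\sigma$ are bounded, \eqref{SPME} is approximately controllable to random targets. It can also be kept near any constraint set, outside a set of times of arbitrarily small measure (Theorem \ref{ThTrack}).
\item If $r\beta(r)\ge\alpha r^2$ with $\alpha>0$, a feedback stabilizes \eqref{PME} globally at any prescribed exponential rate. It also stabilizes \eqref{SPME} when $f$ and $\sigma$ are small (Theorem \ref{ThStab}).
\end{enumerate}

The proof avoids rough linear equations in several variables. Over a short time, the solution issued from $\xi$ is close to $\xi$ plus the solution issued from $0$, \emph{however large the control is}. Hence the states that can be reached from $0$ almost instantly form an additive semigroup. We call them \emph{jumps}. Since the equation is invariant under rotations, a problem in one space variable produces jumps that are radial about any point of the control region. Sums of radial functions with different centres then approximate arbitrary functions on a larger region. That region can serve as a new control region, and so we exhaust $\OO$.

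Several ingredients are borrowed. Enlarging the set of available directions by fast controls is the saturation idea of geometric control, see \cite{AS,GHM}. The fixed point scheme follows \cite{FPZ}. The density of sums of radial functions is the classical uniqueness property of spherical means \cite{CH,AQ}. The one-dimensional step combines Sturm's sign-change principle, the determinant of Karlin and McGregor \cite{KM}, and Landis' idea that solutions decay quickly in thin nodal domains \cite{La}.

Section \ref{SecStatement} contains the assumptions and the definition of jumps, whose basic properties are established in Section \ref{SecJumps}. Radial jumps are constructed in Section \ref{SecRadial}. The controllability theorems are proved in Section \ref{SecGlobal} and applied to \eqref{SPME} in Section \ref{SecAppl}. The Appendix gathers the proofs that use standard techniques.

\medskip
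\noindent\textbf{Notations}
\begin{enumerate}
\item $H=H^{-1}(\OO)$ is the dual of $H^1_0(\OO)$, with $\nm{x}^2=\langle x,(-\Delta)^{-1}x\rangle$. The norm of $L^p(\OO)$ is $|\cdot|_p$. The embedding $L^2(\OO)\subset H$ is dense and compact.
\item We work in the triple $L^2(\OO)\subset H\subset L^2(\OO)^*$. For $w,z\in L^2(\OO)$, the pairing of $\Delta w$ with $z$ is $-\int_\OO wz$.
\item For an open set $G\subset\OO$, a \emph{control on $G$} is an element $u$ of $L^2((0,T)\times G)$, extended by $0$. Its norm is $\|u\|$.
\item $W$ is a cylindrical Wiener process on a filtered probability space $(\Omega,\mathcal F,(\mathcal F_t),\PP)$ satisfying the usual conditions. $\mathcal L_2$ is the space of Hilbert--Schmidt operators from its state space into $H$.
\end{enumerate}

\section{Statement of the problem}\label{SecStatement}

We fix $\Lambda\ge1$ and denote by $\B$ the class of functions $\beta:\R\to\R$ such that
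\begin{equation}\label{Ass}
\begin{cases}
(i)&\beta(0)=0\ \text{ and }\ 0\le\beta(r)-\beta(s)\le\Lambda(r-s)\ \text{ for } r\ge s;\\
(ii)&|\beta(r)|\ge|r|/\Lambda\ \text{ for }|r|\ge\Lambda.
\end{cases}
\end{equation}
Every Lipschitz nondecreasing $\beta$ with $\beta(0)=0$ and $\liminf_{|r|\to\infty}\beta(r)/r>0$ belongs to some $\B$.

\begin{remark}\label{Rem1}
\begin{enumerate}
\item For $\beta\in\B$ and $r,s\in\R$,
\begin{equation}\label{Elem}
|r|\le\Lambda|\beta(r)|+\Lambda,\qquad r\beta(r)\ge\frac{r^2}{\Lambda}-\Lambda,\qquad(\beta(r)-\beta(s))(r-s)\ge\frac{(\beta(r)-\beta(s))^2}{\Lambda}.
\end{equation}
For $0<\delta<1$, the function $\beta_\delta(r)=(1-\delta)\beta(r)+\delta r$ belongs to $\B$ and is strongly monotone.
\item The two-phase Stefan problem corresponds to
\begin{equation}\label{Stefan}
\beta(r)=k_1\min(r,r_0)+k_2(r-r_1)^+,\qquad k_1,k_2>0,\quad0\le r_0\le r_1.
\end{equation}
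The boundary temperature is below the melting temperature when $r_0>0$.
\item Condition (ii) is sharp in the scale of powers \cite{DR,HP}. Suppose that $|\beta(r)|\le C(1+|r|^m)$ with $0<m<1$. Let $\chi$ be a smooth cutoff supported in $\OO\setminus\overline{\OO_0}$ and let $k\ge2/(1-m)$. Kato's inequality gives $\frac{d}{dt}\int|y|\chi^k\le C(1+\int|y|\chi^k)$ for every control. Thus the set reachable from $0$ is not dense.
\end{enumerate}
\end{remark}

By \eqref{Elem}, the operator $-\Delta\beta:L^2(\OO)\to L^2(\OO)^*$ is Lipschitz, monotone and coercive. Hence, for $\xi\in H$ and a control $u$ on $\OO$, the problem $\partial_ty=\Delta\beta(y)+u$, $y(0)=\xi$, has a unique solution
\[
y^{\xi,u}\in C([0,T];H)\cap L^2(0,T;L^2(\OO)).
\]
We write $S(t)\xi=y^{\xi,0}(t)$. The maps $f:H\to H$ and $\sigma:H\to\mathcal L_2$ are always assumed to be Lipschitz. Then \eqref{SPME} is well posed for $\xi\in L^2(\Omega,\mathcal F_0;H)$ and progressively measurable, square integrable controls, and It\^o's formula holds for $\nm{\cdot}^2$; see \cite[Theorems 4.2.4 and 4.2.5]{LRo} and \cite{BDR}.

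\begin{definition}\label{DefJump}
Let $G\subset\OO$ be open. An element $\psi\in H$ is a \textbf{jump from $G$} if, for all $\eps,\tau>0$, there is $M<\infty$ with the following property. For every $\beta\in\B$ there is a control $u$ on $G$ such that
\[
\|u\|\le M,\qquad\nm{y^{0,u}(\tau)-\psi}\le\eps.
\]
The set of jumps from $G$ is denoted by $\J(G)$.
\end{definition}

The system can wait at the equilibrium $0$, so it is enough to approach $\psi$ at some time not exceeding $\tau$. The uniformity in $\beta$ will give the linear bounds needed for stabilization. Our main task is to prove that $\J(\OO_0)=H$.

\section{The set of jumps}\label{SecJumps}
\subsection{Basic estimates}

\begin{proposition}\label{PropBasic}
Let $\beta\in\B$, $\xi,\xi'\in H$, $0\le t\le T$, and let $u$ be a control. The following hold, with $C$ depending only on $\Lambda$, $\OO$ and $T$.
\begin{enumerate}
\item $\nm{y^{\xi,u}(t)-y^{\xi',u}(t)}\le\nm{\xi-\xi'}$.
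\item If $\xi\in L^2(\OO)$, then
\begin{equation}\label{Super}
\nm{y^{\xi,u}(t)-y^{0,u}(t)-\xi}^2\le\Lambda t|\xi|_2^2.
\end{equation}
\item Let $h=T/n$, $\psi_j=\int_{(j-1)h}^{jh}u(s)ds$, $x_0=0$ and $x_j=S(h)x_{j-1}+\psi_j$. Then
\[
\nm{y^{0,u}(T)-x_n}^2\le\Lambda h^2\|u\|^2.
\]
\item $\int_0^T|y^{\xi,u}|_2^2\,ds\le C(1+\nm{\xi}^2+\|u\|^2)$. If $\xi\in L^2(\OO)$, then $|S(t)\xi|_2\le C(1+|\xi|_2)$.
\item If $y_\delta^{\xi,u}$ is the solution associated with $\beta_\delta$, then
\[
\nm{y_\delta^{\xi,u}(t)-y^{\xi,u}(t)}^2\le C\delta(1+\nm{\xi}^2+\|u\|^2).
\]
\end{enumerate}
\end{proposition}

The proof is in the Appendix. The essential point is that the right-hand side of \eqref{Super} does not involve $u$.

\subsection{Addition of jumps and enlargement of the control region}

\begin{proposition}\label{PropJumps}
Let $G,G'\subset\OO$ be open.
\begin{enumerate}
\item $\J(G)$ is closed in $H$ and contains $L^2(G)$.
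\item Let $\mathcal K\subset H$ and $\mathcal K'\subset\J(G)$ be compact, and let $\eps>0$. For every sufficiently small $\tau$ there is $M$ such that, for all $\beta\in\B$, $\xi\in\mathcal K$ and $\psi\in\mathcal K'$, some control $u$ on $G$ satisfies
\[
\|u\|\le M,\qquad\nm{y^{\xi,u}(\tau)-\xi-\psi}\le\eps.
\]
\item $\J(G)+\J(G)\subset\J(G)$.
\item If $L^2(G')\subset\J(G)$, then $\J(G')\subset\J(G)$.
\end{enumerate}
\end{proposition}

\begin{proof}
1. Closedness follows from the definition. For $\psi\in L^2(G)$, take $u=\psi/\tau$. Proposition \ref{PropBasic}(3) with $n=1$ gives $\nm{y^{0,u}(\tau)-\psi}^2\le\Lambda\tau|\psi|_2^2$.

2. By Proposition \ref{PropBasic}(1) and (2), for every $\xi'\in L^2(\OO)$ and every $u$,
\[
\nm{y^{\xi,u}(\tau)-y^{0,u}(\tau)-\xi}\le2\nm{\xi-\xi'}+\sqrt{\Lambda\tau}\,|\xi'|_2.
\]
Take $\xi'$ in a finite $\eps/8$-net of $\mathcal K$ contained in $L^2(\OO)$. The right-hand side is then at most $\eps/2$ for small $\tau$. It remains to apply Definition \ref{DefJump}, with precision $\eps/4$, to the points of a finite $\eps/4$-net in $\mathcal K'$.

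3. First approach $\psi_1$. Then use the control of assertion 2 for $\xi=\psi_1$ and $\psi=\psi_2$. The two errors add, by Proposition \ref{PropBasic}(1).

4. Let $\psi\in\J(G')$ and $\eps,\tau>0$. There is $M'$ such that, for each $\beta$, some control $v$ on $G'$ satisfies $\|v\|\le M'$ and $\nm{y^{0,v}(\tau/2)-\psi}\le\eps$. Apply Proposition \ref{PropBasic}(3) to $v$ on $[0,\tau/2]$. For some $n$ independent of $\beta$ we get $\nm{x_n-\psi}\le2\eps$.

The increments $\psi_j$ lie in a closed ball $\mathcal K'$ of $L^2(G')$. By Proposition \ref{PropBasic}(4), the states $S(h)x_{j-1}$ lie in a closed ball $\mathcal K$ of $L^2(\OO)$. Both balls are independent of $\beta$ and compact in $H$, and $\mathcal K'\subset\J(G)$. Assertion 2 provides controls $u_j$ on $G$, of duration at most $\tau/(2n)$, which steer $S(h)x_{j-1}$ to within $\eps/n$ of $x_j$. Their norms are bounded independently of $\beta$.

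Start from $0$ and, for $j=1,\dots,n$, use the zero control for a time $h$ and then $u_j$. The total duration is at most $\tau$. By Proposition \ref{PropBasic}(1), the final state is within $\eps$ of $x_n$, hence within $3\eps$ of $\psi$.
\end{proof}

\section{Radial jumps}\label{SecRadial}
\subsection{A uniqueness property in one space variable}

Fix $\Gamma\ge1$ and $Q=(0,\tau)\times J$, where $J$ is a bounded open interval. In this subsection, a \emph{solution} is a function $\phi\in C^{1,2}(Q)$ such that $|\phi|\le1$ and
\[
\partial_t\phi=a\,\partial_x^2\phi+b\,\partial_x\phi,
\]
for some Lipschitz functions $a,b$ on $\R^2$ with $\Gamma^{-1}\le a\le\Gamma$ and $|b|\le\Gamma$. The coefficients may vary from one solution to another. No estimate will depend on their Lipschitz constants.

\begin{proposition}\label{PropUC}
Let $\phi$ be a uniform limit on $Q$ of solutions $\phi_\nu$. If $\phi=0$ on $(0,\tau)\times J_0$ for some nonempty open interval $J_0\subset J$, then $\phi=0$ on $Q$.
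\end{proposition}

For measurable coefficients independent of time, results of this kind are in \cite{AE}. We need time-dependent coefficients, so we give a full proof. It compares two estimates: solutions have few visible sign changes, whereas many sign changes can be created at a moderate cost.

The \emph{diffusion issued from $(t_1,x)$} is the solution of
\[
dY_r=b(t_1-r,Y_r)dr+\sqrt{2a(t_1-r,Y_r)}\,dB_r,\qquad Y_0=x,
\]
where $B$ is an auxiliary real Brownian motion. If $\phi$ is a solution, then $\phi(t_1-r,Y_r)$, stopped on leaving a compact subset of $Q$, is a martingale. We use three standard estimates, in which $\eps_0$ and $C_0$ are positive and depend only on $\Gamma$.
\begin{enumerate}
\item[(D1)] If $\rho\ge2\Gamma t$, then $\PP(\sup_{r\le t}|Y_r-x|\ge\rho)\le2e^{-\rho^2/(16\Gamma t)}$.
\item[(D2)] If $\rho\le1$ and $D\subset[0,\rho^2]\times\R$ is a Borel set of area at most $\eps_0\rho^3$, then $\PP((r,Y_r)\in D\text{ for all }r\le\rho^2)\le e^{-1}$.
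\item[(D3)] If $\rho\le1$ and $|V|\le1/\rho$, then $\PP(|Y_r-x-Vr|<\rho\text{ for all }r\le t)\ge e^{-C_0t/\rho^2}$.
\end{enumerate}
The first is the exponential martingale inequality. The second follows by scaling from Krylov's estimate $\E\int_0^1|g(r,Y_r)|dr\le C(\Gamma)\|g\|_{L^2(\R^2)}$, see \cite[Chapter 2, Section 3]{Kr}. For the third, let $w(z)=(1-z^2)^2$. If $|z|\le1$ and $|b'|\le\Gamma+1$, then
\[
aw''+b'w'\ge8/\Gamma-20\Gamma(1-z^2)\ge-C_0w.
\]
Thus $e^{C_0r/\rho^2}w((Y_r-x-Vr)/\rho)$, stopped when it vanishes, is a submartingale starting at $1$. This gives (D3).

For a function $g$ on an interval $I$ and $\eta\ge0$, let $N_\eta(g;I)$ be the supremum of the integers $N$ for which there are $x_1<\dots<x_N$ in $I$ with $|g(x_i)|>\eta$ and $g(x_i)g(x_{i+1})<0$.

\begin{proposition}\label{PropFew}
For every $\gamma>0$ there is $K=K(\gamma,\Gamma)\ge1$ with the following property. Let $t_0\in(0,\tau)$ and $[x_0-KR,x_0+KR]\subset J$. For $s\ge s_0(\gamma,\Gamma,R,t_0)$, every solution satisfies
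\[
N_{e^{-s}}\big(\phi(t_0,\cdot);[x_0-R,x_0+R]\big)\le\gamma s.
\]
\end{proposition}

\begin{proof}
Take $x_0=0$. Let $m=m(\gamma,\Gamma)$ be an integer to be chosen, and set
\[
K=2^{m+1},\qquad\tau_k=\frac{4^kR^2}{32\Gamma s},\quad0\le k\le m.
\]
For large $s$ we have $\tau_m<\min(t_0,1)$ and $2^kR\ge2\Gamma\tau_k$. Suppose that there are $N>\gamma s$ alternation points $x_1<\dots<x_N$ in $[-R,R]$ with $|\phi(t_0,x_i)|>e^{-s}$.

Call a continuous path $\pi$ on $[0,\tau_m]$ \emph{good} if $|\pi(r)|<2^{k+1}R$ whenever $r\le\tau_k$ and $1\le k\le m$, and if $\phi(t_0-r,\pi(r))$ never vanishes. For the diffusion issued from $(t_0,x_i)$, the first requirement fails with probability at most $2me^{-2s}$, by (D1). Stop the martingale $\phi(t_0-r,Y_r)$ when it vanishes, when $|Y_r|=KR$, or at time $\tau_m$. Since $|\phi|\le1$, we get, for large $s$,
\begin{equation}\label{Good}
\PP(Y\text{ is good})\ge e^{-s}-2me^{-2s}\ge\tfrac12e^{-s}.
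\end{equation}
Choose one good path $\pi_i$ from each $x_i$. Good paths from consecutive points cannot meet, because $\phi$ has opposite signs along them. Hence $\pi_1<\dots<\pi_N$. For $1<i<N$, every good path from $x_i$ stays in the corridor
\[
D_i=\{(r,x):\ \pi_{i-1}(r)<x<\pi_{i+1}(r)\}.
\]
Each point belongs to at most two corridors.

Divide each $[\tau_{k-1},\tau_k]$ into $q$ steps of length $\rho_k^2=3\tau_{k-1}/q$. Over one such step, the areas of the corridors add up to at most $2^{k+3}R\rho_k^2$. Call a corridor \emph{thin} over this step if its area there is at most $\eps_0\rho_k^3$. The number of corridors that are not thin is at most
\[
\frac{2^{k+3}R}{\eps_0\rho_k}=C_1\sqrt{sq},\qquad C_1=C_1(\Gamma).
\]
Take $q=\lfloor\gamma^2s/(16C_1^2)\rfloor$. For large $s$ this number is at most $\gamma s/4\le(N-2)/2$. So some corridor is thin over at least half of the $mq$ steps. The Markov property, (D2) and \eqref{Good} give $\frac12e^{-s}\le e^{-mq/2}$. If $m\ge64C_1^2/\gamma^2$, then $mq/2\ge2s-m/2$, and this is impossible for large $s$.
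\end{proof}

\begin{proposition}\label{PropMany}
Fix coefficients $a,b$, a time $t_0$ and $t>0$. For bounded continuous $g$, let $Pg(x)=\E g(Y_t)$, where $Y$ is issued from $(t_0+t,x)$.
\begin{enumerate}
\item $N_0(Pg;\R)\le N_0(g;\R)$.
\item Let $\ell\le1$, let $n$ be even with $\ell^2/n\le t\le2\ell^2/n$, and set $h=\ell/(6n)$. Let $x_1<\dots<x_n$ and $x_1'<\dots<x_n'$ lie in one interval of length $\ell$, each family having gaps at least $h$. Then there is a continuous $g$, supported in $\bigcup_j[x_j'-h/2,x_j'+h/2]$, such that $|g|\le e^{C_2n}$ and $Pg$ takes alternately the values $1$ and $-1$ at more than $n/2$ of the points $x_i$. Here $C_2=C_2(\Gamma)$.
\end{enumerate}
\end{proposition}

\begin{proof}
1. The function $F_g(r,x)=\E[g(Y_t)\mid Y_r=x]$ is continuous on $[0,t]\times\R$, and $F_g(r,Y_r)$ is a bounded martingale. If $Pg(x)\ne0$, optional stopping provides a continuous path from $x$ along which $F_g$ does not vanish on $[0,t]$. Paths carrying opposite signs do not meet. Thus alternation points of $Pg$ lead to equally many alternation points of $g$.

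2. Choose continuous functions $0\le\chi_j\le1$, equal to $1$ within distance $h/4$ of $x_j'$ and to $0$ at distance at least $h/2$. Let $\mathsf G=(P\chi_j(x_i))_{i,j\le n}$, and let $Y^1,\dots,Y^n$ be independent diffusions issued from the points $(t_0+t,x_i)$. The process $\det(F_{\chi_j}(r,Y_r^i))$ is a bounded continuous martingale. It vanishes when two of the diffusions meet. If they have not met by time $t$, they are still ordered, and the process ends at $\prod_i\chi_i(Y_t^i)$. This gives the Karlin--McGregor formula
\[
\det\mathsf G=\E\Big[\prod_i\chi_i(Y_t^i);\ \text{no two paths meet on }[0,t]\Big].
\]
The tubes of radius $\rho=h/4$ around the segments from $(0,x_i)$ to $(t,x_i')$ are disjoint. Their slopes are at most $\ell/t\le1/\rho$, and $t/\rho^2\le1152\,n$. By (D3), $\det\mathsf G\ge e^{-Cn^2}$ with $C=1152\,C_0$.

Let $\Delta_k>0$ be the largest absolute value of a $k\times k$ minor of $\mathsf G$. The rows of $\mathsf G$ are nonnegative with sums at most $1$, so $\Delta_{n/2}\le1$. Hence $\Delta_k/\Delta_{k-1}\ge e^{-2Cn}$ for some $k>n/2$. By Cramer's rule, a submatrix realizing $\Delta_k$ has an inverse with entries bounded by $e^{2Cn}$. We can therefore prescribe alternating values $\pm1$ at the corresponding $k$ points by a function $g=\sum_jc_j\chi_j$ with $|c_j|\le ne^{2Cn}$.
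\end{proof}

\begin{proof}[Proof of Proposition \ref{PropUC}]
Set $\kappa=\max(C_2+1,512\Gamma)$, and let $K$ be given by Proposition \ref{PropFew} for $\gamma=1/(2\kappa)$. Suppose that $\phi\not\equiv0$.

\textbf{1. Choice of a time and of an interval.} Let $Z(t)=\{x\in J:\phi(t,x)=0\}$. The times at which $\phi(t,\cdot)\not\equiv0$ form a nonempty open set. This set contains a Lebesgue point $t_0$ of the map $t\mapsto\mathbf 1_{Z(t)}\in L^1(J)$. So there are $t_k\downarrow0$ with $\mathbf 1_{Z(t_0+t_k)}\to\mathbf 1_{Z(t_0)}$ in $L^1(J)$.

The set $Z(t_0)$ contains one open interval and misses another. Slide an interval of small length $\ell\le1$ from the first to the second. We find an interval $I$ of length $\ell$ with $|I\cap Z(t_0)|=\ell/2$, whose centre lies in a compact subset of $J$ independent of $\ell$. Take this centre as the origin and set $R=\kappa\ell$. We fix $\ell$ so small that $[-KR,KR]\subset J$. Finally, we fix $\mu>0$ such that
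\[
E=\{x\in I:\ |\phi(t_0,x)|>3\mu\}
\]
has measure at least $\ell/3$.

\textbf{2. A datum with few sign changes.} Let $t=t_k$ with $k$ large. Choose an even $n$ with $\ell^2/n\le t\le2\ell^2/n$, and set $h=\ell/(6n)$ and $s=\kappa n$. Both $I\cap Z(t_0+t)$ and $E$ have measure at least $\ell/3=2nh$. They therefore contain families $(x_i)_{i\le n}$ and $(x_j')_{j\le n}$, respectively, with gaps at least $h$.

Choose $\nu$ with $|\phi_\nu-\phi|\le e^{-s}$, and define $P$ with the coefficients of $\phi_\nu$. Let $0\le\chi\le1$ be continuous, supported in $[-R,R]$ and equal to $1$ on $[-R/2,R/2]$. Set
\[
g_0=\chi\,\operatorname{sgn}(\phi_\nu(t_0,\cdot))\,\big(|\phi_\nu(t_0,\cdot)|-e^{-s}\big)^+.
\]
Proposition \ref{PropFew} gives $N_0(g_0;\R)\le\gamma s=n/2$. By (D1) with $\rho=R/4$, the diffusion issued from $(t_0+t,x_i)$ leaves $(-R/2,R/2)$ by time $t$ with probability at most $2e^{-\kappa^2n/(512\Gamma)}\le2e^{-s}$. Optional stopping yields $|Pg_0(x_i)-\phi_\nu(t_0+t,x_i)|\le5e^{-s}$. Since $\phi(t_0+t,x_i)=0$,
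\begin{equation}\label{Small}
|Pg_0(x_i)|\le6e^{-s},\qquad1\le i\le n.
\end{equation}

\textbf{3. A perturbation that preserves all signs.} Let $g$ be given by Proposition \ref{PropMany}(2), and set $g_1=g_0+7e^{-s}g$. For large $k$, the uniform continuity of $\phi(t_0,\cdot)$ on $[-R,R]$ gives $|g_0|\ge\mu$ on the support of $g$. Moreover, $7e^{-s}|g|\le7e^{-n}<\mu$. Thus $g_1$ and $g_0$ have the same sign everywhere, and $N_0(g_1;\R)\le n/2$. But \eqref{Small} gives $N_0(Pg_1;\R)>n/2$. This contradicts Proposition \ref{PropMany}(1).
\end{proof}

\subsection{The linear radial problem}

Let $B=B_R\subset\OO$ be an open ball. In the rest of this section all balls have the same centre, and \emph{radial} refers to this centre (it means even if $d=1$). Fix $0<R_0<R$ and a radial $\psi\in C_c^\infty(B)$. Choose $R_1\in(R_0,R)$ with $\operatorname{supp}\psi\subset B_{R_1}$, and let $A=B\setminus\overline{B_{R_1}}$.

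We want to approach $\psi$ while keeping the solution small on $A$ during the whole time interval. This will allow us to transplant it into $\OO$.

Let $\mathcal A$ be the set of measurable functions $a:(0,\tau)\times B\to[\Lambda^{-1},\Lambda]$ that are radial in $x$. For $a\in\mathcal A$ and a radial control $v$ on $B_{R_0}$, the problem
\[
\partial_tz=\Delta(az)+v,\qquad z(0)=0,
\]
is coercive in the triple $L^2(B)\subset H^{-1}(B)\subset L^2(B)^*$. Its solution is unique, hence radial. We set
\[
\mathcal T_av=\big(z(\tau),\,z|_{(0,\tau)\times A}\big)\in\mathcal Y:=H^{-1}(B)\times L^2((0,\tau)\times A).
\]
We have the stability property
\begin{equation}\label{Stab}
a_n\to a\text{ a.e.},\quad v_n\rightharpoonup v\qquad\Longrightarrow\qquad\mathcal T_{a_n}v_n\rightharpoonup\mathcal T_av.
\end{equation}
Indeed, the solutions $z_n$ are bounded in $L^2((0,\tau)\times B)\cap C([0,\tau];H^{-1}(B))$, and $z_n\rightharpoonup z$ implies $a_nz_n\rightharpoonup az$.

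\begin{proposition}\label{PropLin}
For all $\eps,\tau>0$ there is $M$ such that, for every $a\in\mathcal A$, some radial control $v$ on $B_{R_0}$ satisfies $\|v\|\le M$ and $\|\mathcal T_av-(\psi,0)\|_{\mathcal Y}\le\eps$.
\end{proposition}

\begin{proof}
By mollification and \eqref{Stab}, it suffices to treat coefficients that are smooth on $[0,\tau]\times\overline B$. Suppose that, for each integer $\nu$, the assertion fails with $M=\nu$ for a smooth coefficient $a_\nu$. By the Hahn--Banach theorem in the radial subspace of $\mathcal Y$, there is a radial pair $(\varphi_\nu^0,h_\nu)\in H_0^1(B)\times L^2((0,\tau)\times A)$ of norm one such that
\begin{equation}\label{HB}
\int_B\psi\varphi_\nu^0\ge\eps+\nu\,\|\mathcal T_{a_\nu}^*(\varphi_\nu^0,h_\nu)\|.
\end{equation}
Integration by parts shows that $\mathcal T_{a_\nu}^*(\varphi_\nu^0,h_\nu)$ is the restriction to $(0,\tau)\times B_{R_0}$ of the radial solution of
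\[
-\partial_t\varphi_\nu=a_\nu\Delta\varphi_\nu+\mathbf 1_Ah_\nu,\qquad\varphi_\nu|_{\partial B}=0,\qquad\varphi_\nu(\tau)=\varphi_\nu^0.
\]
Multiplying by $\Delta\varphi_\nu$, we obtain
\[
\sup_{t\le\tau}\int_B|\nabla\varphi_\nu|^2+\int_0^\tau\!\!\int_B\big(|\Delta\varphi_\nu|^2+|\partial_t\varphi_\nu|^2\big)\le C(\Lambda).
\]
So a subsequence converges in $C([0,\tau];L^2(B))$ to some $\varphi$. The functions are radial and bounded in $H^1$, so the convergence is uniform for $t\in[0,\tau]$ and radii $\rho\in[R_0/2,R]$. By \eqref{HB},
\[
\varphi=0\ \text{ on }(0,\tau)\times B_{R_0},\qquad\int_B\psi\varphi(\tau)\ge\eps.
\]
For $0<t<\tau$ and $R_0/2<\rho<R_1$, the function $\varphi_\nu$ is smooth and satisfies
\[
-\partial_t\varphi_\nu=a_\nu\partial_\rho^2\varphi_\nu+a_\nu\frac{d-1}{\rho}\partial_\rho\varphi_\nu.
\]
Reverse time, divide by a constant, and extend the coefficients to Lipschitz functions on $\R^2$ with the same bounds. Proposition \ref{PropUC} applies and gives $\varphi=0$ on $(0,\tau)\times B_{R_1}$. By continuity, $\varphi(\tau)=0$ on the support of $\psi$, a contradiction.
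\end{proof}

\subsection{The nonlinear radial problem}

\begin{proposition}\label{PropRadial}
If $B_R\subset\OO$ and $0<R_0<R$, every radial $\psi\in C_c^\infty(B_R)$ belongs to $\J(B_{R_0})$.
\end{proposition}

\begin{proof}
Let $\eps,\tau\in(0,1)$, and let $M$ be given by Proposition \ref{PropLin}. The constants $C$ below do not depend on $\eps$, $\tau$, $M$ or $\beta\in\B$. In the first two steps we assume that $\beta$ is strongly monotone, with some constant $\delta>0$.

\textbf{1. A fixed point on the ball.} Let $a_\beta(r)=\beta(r)/r$ for $|r|\ge\Lambda$, and interpolate affinely on $[-\Lambda,\Lambda]$. Then $a_\beta$ is continuous with values in $[\Lambda^{-1},\Lambda]$, and
\[
\beta(r)=a_\beta(r)r+g_\beta(r),\qquad|g_\beta|\le\Lambda^2.
\]
Let $\mathcal U$ be the set of radial controls on $B_{R_0}$ of norm at most $M$. It is convex, and it is compact and metrizable for the weak topology. For $u\in\mathcal U$, let $p^u$ be the radial solution of $\partial_tp=\Delta\beta(p)+u$, $p(0)=0$, on the domain $B$. Set
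\[
\Phi(u)=\big\{v\in\mathcal U:\ \|\mathcal T_{a_\beta(p^u)}v-(\psi,0)\|_{\mathcal Y}\le\eps\big\}.
\]
This set is convex, and it is nonempty by Proposition \ref{PropLin}.

If $u_n\rightharpoonup u$, then $(p^{u_n})$ is relatively compact in $L^2(0,\tau;H^{-1}(B))$ by the Aubin--Lions lemma. Hence
\[
\delta\int_0^\tau\!\!\int_B|p^{u_n}-p^u|^2\le\int_0^\tau\langle u_n-u,p^{u_n}-p^u\rangle_{H^{-1}(B)}\,dt\longrightarrow0.
\]
Along a subsequence, $a_\beta(p^{u_n})\to a_\beta(p^u)$ a.e. By \eqref{Stab}, the graph of $\Phi$ is closed. The Kakutani--Fan--Glicksberg theorem gives $u\in\Phi(u)$.

Write $p=p^u$ and $a=a_\beta(p)$. Then $p=z+z'$, where $z$ is the linear solution with control $u$ and
\[
\partial_tz'=\Delta(az'+g_\beta(p)),\qquad z'(0)=0.
\]
The energy identity gives $\|z'(\tau)\|_{H^{-1}(B)}^2+\Lambda^{-1}\int_0^\tau\int_B|z'|^2\le C\tau$. Therefore
\begin{equation}\label{pEst}
\|p(\tau)-\psi\|_{H^{-1}(B)}^2+\int_0^\tau\!\!\int_Ap^2\le C(\eps^2+\tau).
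\end{equation}

\textbf{2. From the ball to $\OO$.} Fix $\chi\in C_c^\infty(B)$ with $0\le\chi\le1$ and $\chi=1$ near $\overline{B_{R_1}}$. Multiplication by $\chi$ is bounded from $H^{-1}(B)$ to $H$. The function $q=\chi p$, extended by zero, satisfies in $L^2(\OO)^*$
\[
\partial_tq=\Delta(\beta(q)+k)+e+u,
\]
where
\[
k=\chi\beta(p)-\beta(\chi p),\qquad e=\beta(p)\Delta\chi-2\operatorname{div}(\beta(p)\nabla\chi).
\]
To check this, test the equation for $p$ with $\chi\zeta$, where $\zeta\in H_0^1(\OO)$ and $\Delta\zeta\in L^2(\OO)$. We have $|k|\le\Lambda|p|\mathbf 1_A$ and $\nm{e}^2\le C\int_Ap^2$.

Let $y=y^{0,u}$ be the solution on $\OO$ and let $w=\beta(y)-\beta(q)$. By \eqref{Elem}, $|y-q|\le\Lambda|w|+C(1+|p|)$ on $A$. Using \eqref{Elem} again, and then Young's inequality,
\[
\frac12\frac d{dt}\nm{y-q}^2\le-\frac{|w|_2^2}{\Lambda}+\int_A|k||y-q|+\nm{e}\nm{y-q}\le C\int_A(1+p^2)+\nm{y-q}^2.
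\]
Gronwall's lemma, \eqref{pEst} and the identity $\chi\psi=\psi$ give
\begin{equation}\label{yEst}
\nm{y^{0,u}(\tau)-\psi}^2\le C(\eps^2+\tau),\qquad\|u\|\le M.
\end{equation}

\textbf{3. General $\beta$.} Apply the first two steps to $\beta_\delta$ and use the resulting control for $\beta$. Since $M$ does not depend on $\delta$, Proposition \ref{PropBasic}(5) shows that \eqref{yEst} still holds, with $4C$ in place of $C$, when $\delta$ is small. As $\eps$ and $\tau$ are arbitrarily small, $\psi\in\J(B_{R_0})$.
\end{proof}

\section{Global controllability}\label{SecGlobal}
\subsection{The approximate controllability result}

\begin{theorem}\label{ThApprox}
Let $\OO\subset\R^d$ be bounded, open and connected, and let $\OO_0\subset\OO$ be open and nonempty. For all $T,\eps,\rho>0$ and $\zeta\in H$ there is $M$ with the following property. For every $\beta\in\B$ and every $\xi\in H$ with $\nm{\xi}\le\rho$, some control $u$ on $\OO_0$ satisfies
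\[
\|u\|\le M,\qquad\nm{y^{\xi,u}(T)-\zeta}\le\eps.
\]
\end{theorem}

\begin{proof}
\textbf{1. The largest available control region.} By Proposition \ref{PropJumps}(1) and (3),
\[
\mathcal V=\{\psi\in H:\ \R\psi\subset\J(\OO_0)\}
\]
is a closed linear subspace containing $L^2(\OO_0)$. Let $\mathcal V^\perp\subset H_0^1(\OO)$ be its annihilator. Let $G$ be the largest open subset of $\OO$ on which every $\varphi\in\mathcal V^\perp$ vanishes a.e. Then $\OO_0\subset G$, and $L^2(G)\subset\mathcal V$ by the Hahn--Banach theorem. Proposition \ref{PropJumps}(4) gives $\J(G)\subset\J(\OO_0)$.

\textbf{2. This region is the whole domain.} Let $x_0\in G$ and $0<R<\operatorname{dist}(x_0,\partial\OO)$. Let $\mathcal D$ be the space of functions $k\in C^\infty(\R)$ that vanish on a neighbourhood of $[R^2,\infty)$. For $x$ close to $x_0$ we have $x\in G$ and $B(x,R)\subset\OO$. By Proposition \ref{PropRadial}, the function $k(|\cdot-x|^2)$ and all its multiples lie in $\J(G)$. So this function lies in $\mathcal V$. Thus, for $\varphi\in\mathcal V^\perp$ and $k\in\mathcal D$,
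\[
\int\varphi(z)\,k(|z-x|^2)\,dz=0\qquad\text{for all $x$ near $x_0$.}
\]
Differentiating at $x=x_0$, we get $\int\varphi(x_0+z)\,\partial^\gamma[k(|z|^2)]\,dz=0$ for every multi-index $\gamma$.

Now $\partial^\gamma[k(|z|^2)]$ equals $2^{|\gamma|}z^\gamma k^{(|\gamma|)}(|z|^2)$ plus a sum of terms $z^{\gamma'}\tilde k(|z|^2)$ with $|\gamma'|<|\gamma|$ and $\tilde k\in\mathcal D$. Moreover, differentiation maps $\mathcal D$ onto itself. By induction on $|\gamma|$,
\[
\int\varphi(x_0+z)\,k(|z|^2)\,z^\gamma\,dz=0\qquad\text{for all }\gamma\text{ and all }k\in\mathcal D.
\]
Polynomials are dense in $L^2(B(0,R))$, so $\varphi=0$ a.e. on $B(x_0,R)$. Hence $G$ contains the ball of centre $x_0$ and radius $\operatorname{dist}(x_0,\partial\OO)$, for every $x_0\in G$. It follows that $G$ is closed in $\OO$, and so $G=\OO$. Therefore $\mathcal V^\perp=\{0\}$ and $\J(\OO_0)=H$.

\textbf{3. Conclusion.} By the two bounds in Proposition \ref{PropBasic}(4), the states $S(t)\xi$ with $T/2\le t\le T$, $\nm{\xi}\le\rho$ and $\beta\in\B$ lie in one closed ball $\mathcal K$ of $L^2(\OO)$. Apply Proposition \ref{PropJumps}(2) with $\mathcal K'=\zeta-\mathcal K$ and a small $\tau\le T/2$. Use the zero control on $[0,T-\tau]$, and then the jump $\psi=\zeta-S(T-\tau)\xi$.
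\end{proof}

\subsection{The exact controllability result}

In this subsection $\partial\OO$ is of class $C^\infty$. We call $\beta\in\B$ \emph{regular} if $\beta\in C^\infty(\R)$ and $\inf\beta'>0$. We need the following facts of a standard nature, proved in the Appendix. The third is a local result of the same type as those in \cite{Be,LZ}.

\begin{proposition}\label{PropLocal}
\begin{enumerate}
\item If $\beta\in\B$ and $r\beta(r)\ge\alpha r^2$ for some $\alpha>0$, then for each $t_0>0$ there is $C$ such that $|S(t)\xi|_\infty\le C\nm{\xi}$ for $t\ge t_0$.
\item If $\beta$ is regular, then $S(\cdot)\xi$ is smooth on $(0,\infty)\times\overline\OO$ and vanishes on $\partial\OO$. For $t>0$, the map $S(t):H\to C^2(\overline\OO)$ is continuous.
\item Let $\beta$ be regular, let $\bar y$ be an uncontrolled solution that is smooth on $[0,T]\times\overline\OO$, and let $\eta>0$. If $\xi\in C^2(\overline\OO)$ vanishes on $\partial\OO$ and is close enough to $\bar y(0)$ in $C^2(\overline\OO)$, then some control $u$ on $\OO_0$ satisfies $y^{\xi,u}(T)=\bar y(T)$ and $|y^{\xi,u}-\bar y|\le\eta$.
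\end{enumerate}
\end{proposition}

\begin{theorem}\label{ThExact}
Let $\OO\subset\R^d$ be a smooth bounded domain, $\OO_0\subset\OO$ a nonempty open set, $\beta\in\B$ and $T>0$.
\begin{enumerate}
\item If $\beta$ is regular, then for all $\xi,\bar\xi\in H$ there is a control $u$ on $\OO_0$ such that $y^{\xi,u}(T)=S(T)\bar\xi$.
\item If $\beta$ is $C^\infty$ near $0$ and $\beta'(0)>0$, then for every $\xi\in H$ there is a control $u$ on $\OO_0$ such that $y^{\xi,u}(T)=0$. This applies to the Stefan problem \eqref{Stefan} with $r_0>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
1. By Theorem \ref{ThApprox}, we can make $y(T/3)$ arbitrarily close to $S(T/3)\bar\xi$ in $H$. Use the zero control on $[T/3,2T/3]$. By Proposition \ref{PropLocal}(2), $y(2T/3)$ is arbitrarily close to $S(2T/3)\bar\xi$ in $C^2(\overline\OO)$. Proposition \ref{PropLocal}(3) completes the proof.

2. The assumptions give $r\beta(r)\ge\alpha r^2$ on $\R$ for some $\alpha>0$. They also give a regular $\tilde\beta$, possibly in a larger class $\mathcal B_{\Lambda'}$, which agrees with $\beta$ on some interval $[-\eta,\eta]$. Make $\nm{y(T/4)}$ small by Theorem \ref{ThApprox}, and use the zero control on $[T/4,3T/4]$. By Proposition \ref{PropLocal}(1), $|y|\le\eta$ on $[T/2,3T/4]$. On this interval $y$ solves the equation with $\tilde\beta$, so $y(3T/4)$ is small in $C^2(\overline\OO)$. Apply Proposition \ref{PropLocal}(3) to $\tilde\beta$ and $\bar y=0$. The resulting trajectory stays in $[-\eta,\eta]$, so it also solves the equation with $\beta$.
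\end{proof}

\section{Application to state constraints and stabilization}\label{SecAppl}

We return to \eqref{SPME}. Fix $s\ge0$, and let $y$ be the pathwise solution of \eqref{PME} with the same control and with $y(s)=X(s)$. The control cancels in $X-y$. It\^o's formula, the monotonicity of $\beta$ and Gronwall's lemma give
\begin{equation}\label{Compare}
\E\nm{X(t)-y(t)}^2\le3\int_s^t\E\big[\nm{f(X(r))}^2+\|\sigma(X(r))\|_{\mathcal L_2}^2\big]dr,\qquad s\le t\le s+1.
\end{equation}

\begin{theorem}\label{ThTrack}
Let $\beta\in\B$, let $f$ and $\sigma$ be bounded, and let $\xi\in L^2(\Omega,\mathcal F_0;H)$. Let $Z$ be an adapted process that is continuous from $[0,T]$ to $L^2(\Omega;H)$. For every $\eps>0$ there are a progressively measurable control $u\in L^\infty(\Omega;L^2((0,T)\times\OO_0))$ and a deterministic closed set $I\subset[0,T]$ such that
\[
T\in I,\qquad|I|\ge T-\eps,\qquad\sup_{t\in I}\E\nm{X(t)-Z(t)}^2\le\eps.
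\]
\end{theorem}

\begin{proof}
Write $\|\cdot\|_\Omega$ for the norm of $L^2(\Omega;H)$. For large $n$, set $h=T/n$, $\tau=h/n$ and $t_j=jh$. The control vanishes outside the intervals $[t_j-\tau,t_j]$, $1\le j\le n$, on which we define it successively.

Approximate $X(t_j-\tau)$ and $Z(t_{j-1})$ by $\mathcal F_{t_j-\tau}$-measurable variables with finitely many values. Apply Theorem \ref{ThApprox} to each pair of values. By Proposition \ref{PropBasic}(1), this gives an $\mathcal F_{t_j-\tau}$-measurable control with finitely many values, for which the pathwise solution $y$ starting from $X(t_j-\tau)$ satisfies $\|y(t_j)-Z(t_{j-1})\|_\Omega\le1/n$.

Let $I_j=[t_j,t_{j+1}-\tau]$ for $1\le j<n$, $I_n=\{T\}$ and $I=\bigcup_jI_j$. Then $|I|\ge T-2h$. For $t\in I_j$, \eqref{Compare} gives
\[
\|X(t)-Z(t)\|_\Omega\le C\sqrt h+\frac1n+\|S(t-t_j)Z(t_{j-1})-Z(t_{j-1})\|_\Omega+\|Z(t_{j-1})-Z(t)\|_\Omega.
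\]
The maps $S(r)$ are contractions of $L^2(\Omega;H)$ and converge pointwise to the identity as $r\to0$. The convergence is therefore uniform on the compact set $Z([0,T])$. So the right-hand side tends to $0$ as $n\to\infty$, uniformly in $t\in I$.
\end{proof}

\begin{remark}
\begin{enumerate}
\item Suppose that the filtration is generated by $W$, and take $Z(t)=\E[\zeta\mid\mathcal F_t]$. We find that \eqref{SPME} is approximately controllable to every $\zeta\in L^2(\Omega,\mathcal F_T;H)$, with one localized control in the drift.
\item Let $K\subset H$ be closed and $\xi\in K$ a.s., and take $Z\equiv\xi$. Then the near viability property of \cite{CGM} holds outside a set of times of arbitrarily small measure, with no tangency condition. The price is the use of large controls, during which the state may be far from $K$.
\end{enumerate}
\end{remark}

The last result needs no smoothness. It covers every Lipschitz, strongly monotone $\beta$ that vanishes at $0$.

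\begin{theorem}\label{ThStab}
Let $\beta$ be Lipschitz and nondecreasing, with $\beta(0)=0$ and $r\beta(r)\ge\alpha r^2$ for some $\alpha>0$. For every $c>0$ there are $C,\kappa>0$ and a Borel map $U:H\to L^2((0,1)\times\OO_0)$ with the following property. If
\[
\nm{f(x)}+\|\sigma(x)\|_{\mathcal L_2}\le\kappa\nm{x}\qquad\text{for all }x\in H,
\]
then the feedback $u(n+t)=U(X(n))(t)$, $n=0,1,\dots$, $0<t<1$, gives, for every $\xi\in L^2(\Omega,\mathcal F_0;H)$,
\[
\E\Big[\sup_{t\ge0}e^{ct}\nm{X(t)}^2+\int_0^\infty e^{ct}|u(t)|_2^2\,dt\Big]\le C\,\E\nm{\xi}^2.
\]
\end{theorem}

\begin{proof}
Take $\Lambda$ larger than $1$, $1/\alpha$ and the Lipschitz constant of $\beta$. All the rescaled functions $r\mapsto\beta(\lambda r)/\lambda$, $\lambda>0$, belong to $\B$. Let $\eps=e^{-c}/6$. Apply Theorem \ref{ThApprox} with $T=\rho=1$ and $\zeta=0$, and rescale with $\lambda=\nm{x}$. We obtain $M$ such that every $x\ne0$ admits a control $u_x$ on $\OO_0$ with
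\[
\|u_x\|\le M\nm{x},\qquad\nm{y^{x,u_x}(1)}\le\eps\nm{x}.
\]
Let $(x_i)$ be dense in $H\setminus\{0\}$. Set $U(0)=0$. For $x\ne0$, set $U(x)=u_{x_i}$, where $i$ is the first index with $\nm{x-x_i}\le\eps\nm{x}$. This map is Borel, and
\[
\|U(x)\|\le2M\nm{x},\qquad\nm{y^{x,U(x)}(1)}\le3\eps\nm{x}.
\]
For $\kappa\le1$, It\^o's formula and the inequalities of Burkholder--Davis--Gundy and Gronwall give
\[
\E\sup_{n\le t\le n+1}\nm{X(t)}^2\le C_M\,\E\nm{X(n)}^2.
\]
Together with \eqref{Compare}, this yields, for small $\kappa$,
\[
\E\nm{X(n+1)}^2\le(18\eps^2+6C_M\kappa^2)\,\E\nm{X(n)}^2\le e^{-2c}\,\E\nm{X(n)}^2.
\]
The conclusion follows by summing over $n$.
\end{proof}

\begin{remark}
The constant $M$ comes from a compactness argument, so we have no explicit bound on the cost or on $\kappa$. Superlinear functions such as $\beta(r)=|r|^{m-1}r$, $m>1$, lie outside \eqref{Ass}. We also leave open exact controllability when $\beta$ is not smooth on the range of the target.
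\end{remark}

\section{Appendix}
\subsection*{A1. Proof of Proposition \ref{PropBasic}}

Assertion 1 follows from the monotonicity of $\beta$. Next, let $p,q,e\in L^2(\OO)$ and $w=\beta(p)-\beta(q)$. By \eqref{Elem},
\begin{equation}\label{Key}
-2\int_\OO w\,(p-q-e)\le-\frac2\Lambda|w|_2^2+2|w|_2|e|_2\le\Lambda|e|_2^2.
\end{equation}

2. Take $p=y^{\xi,u}$, $q=y^{0,u}$ and $e=\xi$. The function $D=p-q-e$ satisfies $\partial_tD=\Delta w$ and $D(0)=0$. By \eqref{Key}, $\frac d{dt}\nm{D}^2\le\Lambda|\xi|_2^2$.

3. On $[(j-1)h,jh]$, take $p=y^{0,u}$, $q(t)=S(t-(j-1)h)x_{j-1}$ and $e(t)=\int_{(j-1)h}^tu\,ds$. Again $D=p-q-e$ satisfies $\partial_tD=\Delta w$. Its values at the endpoints are $p((j-1)h)-x_{j-1}$ and $p(jh)-x_j$. By \eqref{Key}, $\nm{D}^2$ increases by at most $\Lambda h^2\int_{(j-1)h}^{jh}|u|_2^2\,ds$. Sum over $j$.

4. The first bound follows from the energy identity, \eqref{Elem} and Gronwall's lemma. For the second, let $j(r)=\int_0^r\beta$, so that
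\[
\frac{r^2-\Lambda^2}{2\Lambda}\le j(r)\le\frac{\Lambda r^2}2.
\]
The semigroup $S$ is the gradient flow in $H$ of the convex lower semicontinuous functional equal to $\int_\OO j(x)$ on $L^2(\OO)$ and to $+\infty$ elsewhere. This functional does not increase along the flow \cite[Chapter III]{Br}.

5. Since $|\beta_\delta(r)-\beta(r)|\le\delta\Lambda|r|$, monotonicity gives $\frac d{dt}\nm{y_\delta-y}^2\le2\delta\Lambda|y_\delta|_2|y_\delta-y|_2$. Now use assertion 4.\ \rule{0.5em}{0.5em}

\subsection*{A2. Proof of Proposition \ref{PropLocal}}

Suppose that $\beta$ is strongly monotone. For $t>0$, the function $y=S(\cdot)\xi$ is then a weak solution of the uniformly parabolic Dirichlet problem $\partial_ty=\operatorname{div}(\beta'(y)\nabla y)$. By the De Giorgi--Nash estimates \cite[Chapter III]{LSU}, it is bounded and H\"older continuous up to the boundary for positive times.

1. By Proposition \ref{PropBasic}(5), it suffices to treat strongly monotone $\beta$, provided that $C$ depends only on $\alpha,\Lambda,\OO,t_0$. Let $\theta=\beta(y)$ and $j_p(r)=\int_0^r|\beta|^{p-2}\beta$ for $p\ge2$. Then
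\[
\frac{|\theta|^p}{p\Lambda}\le j_p(y)\le\frac{|\theta|^p}\alpha,\qquad\frac d{dt}\int_\OO j_p(y)=-\frac{4(p-1)}{p^2}\int_\OO\big|\nabla|\theta|^{p/2}\big|^2.
\]
Hence, for $0<t_1<t_2$,
\[
\sup_{t\ge t_2}\int_\OO|\theta|^p+\int_{t_2}^\infty\!\!\int_\OO\big|\nabla|\theta|^{p/2}\big|^2\le\frac{Cp}{t_2-t_1}\int_{t_1}^{t_2}\!\!\int_\OO|\theta|^p.
\]
Moser's iteration gives $|\theta(t)|_\infty^2\le C\int_0^\infty|\theta|_2^2\,ds$ for $t\ge t_0$. Finally, $\int_0^\infty|\theta|_2^2\,ds\le\Lambda\nm{\xi}^2$ by the energy identity, and $|y|\le|\theta|/\alpha$.

2. The coefficient $\beta'(y)$ is H\"older continuous. Repeated Schauder estimates \cite[Chapters III--V]{LSU} show that $y$ is smooth for $t>0$. With Proposition \ref{PropBasic}(4), they also show that $S(t)$ maps bounded sets of $H$ into bounded sets of $C^3(\overline\OO)$. Continuity into $C^2(\overline\OO)$ follows by compactness from continuity in $H$.

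3. We split time as in \cite{LR,LTT}. Let $D=\beta'\circ\beta^{-1}$, $\bar w=\beta(\bar y)$, $z=\beta(y)-\bar w$ and $v=D(\bar w+z)u$. The equation becomes $Lz=\mathcal N(z)+v$ with zero boundary values, where
\begin{align*}
Lz&=\partial_tz-D(\bar w)\Delta z-D'(\bar w)(\Delta\bar w)z,\\
\mathcal N(z)&=\big(D(\bar w+z)-D(\bar w)\big)\Delta z+\big(D(\bar w+z)-D(\bar w)-D'(\bar w)z\big)\Delta\bar w.
\end{align*}
Fix $p>d+2$. Let $E\subset L^\infty(\OO)$ be the space of functions in $W^{2-2/p,p}(\OO)$ that vanish on $\partial\OO$. On an interval $[s,s+\tau]\subset[0,T]$, set $[z]=\|z\|_{W_p^{1,2}}+\sup_t\|z(t)\|_E$. Maximal regularity \cite[Chapter IV, Section 9]{LSU} and Taylor's formula give
\begin{equation}\label{MR}
[z]\le C\big(\|z(s)\|_E+\|Lz\|_{L^p}\big),\qquad\|\mathcal N(z)-\mathcal N(z')\|_{L^p}\le C\big([z]+[z']\big)[z-z'].
\end{equation}
The second bound holds for $[z],[z']\le1$, and $C$ does not depend on the interval.

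The operator $L$ has smooth coefficients. Fix a ball $\OO_1\Subset\OO_0$. By the Carleman estimate of Fursikov and Imanuvilov \cite[Chapter I]{FI} (see also \cite{FG}), any datum $z(s)\in L^2(\OO)$ of the linear equation can be driven to $0$ in time $\tau$ by a control on $\OO_1$ of norm at most $e^{C/\tau}|z(s)|_2$.

We upgrade this to an $L^p$ control when $z(s)\in E$. Let $z^1$ be the controlled linear solution and $z^0$ the free one. Let $\chi\in C_c^\infty(\OO_0)$ equal $1$ near $\overline{\OO_1}$, and set
\[
\hat z=(1-\chi)z^1+\chi\,\frac{s+\tau-t}{\tau}\,z^0,\qquad v=L\hat z.
\]
Then $\hat z(s)=z(s)$, $\hat z(s+\tau)=0$, and $v$ is supported in $\OO_0$. The function $z^1-z^0$ starts from $0$ and solves the homogeneous equation near $\operatorname{supp}\nabla\chi$. Interior estimates for it, together with \eqref{MR}, give $[\hat z]+\|v\|_{L^p}\le e^{C/\tau}\|z(s)\|_E$.

If $[\hat z]$ is small, \eqref{MR} and the contraction principle solve $Lz'=\mathcal N(\hat z+z')$, $z'(s)=0$, with $[z']\le C[\hat z]^2$. Then $z=\hat z+z'$ solves the nonlinear equation.

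Now split $[0,T)$ into consecutive intervals of lengths $6T/(\pi^2j^2)$, $j\ge1$. Let $m_j$ be the $E$-norm of $z$ at the start of the $j$-th interval. We have shown that, for some constant $C_3$, the condition $m_j\le e^{-C_3j^2}$ allows us to continue the solution over this interval, with
\[
[z]+\|v\|_{L^p}\le e^{C_3j^2}m_j,\qquad m_{j+1}\le e^{C_3j^2}m_j^2.
\]
Since $\sum_jj^22^{-j}=6$, induction gives $m_j\le(e^{6C_3}m_1)^{2^{j-1}}$. If $m_1$ is small, the construction therefore continues for all $j$. Moreover, $v\in L^p$, $z$ is uniformly small, and $z(t)\to0$ as $t\to T$. The control $u=v/D(\bar w+z)$ has the required properties.\ \rule{0.5em}{0.5em}

\end{document}
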